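\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title[The critical dimension for maximal arithmetic degree]
{Points with maximal arithmetic degree for rational maps: the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sU}{\mathsf{U}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notation}{Notation and Conventions}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

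\begin{document}

\begin{abstract}
Sano and Shibata proved that a surjective self-morphism of a projective variety over a number field, of dynamical degree greater than one, has a Zariski dense set of algebraic points with maximal arithmetic degree and disjoint orbits. They asked whether the same holds for rational maps. We determine the dimensions in which it holds for all birational maps. It holds in dimension at most three, even over a single number field if the variety is unirational. In every dimension $N\geq 4$, there is a birational self-map of $\PP^N_\Q$ for which no algebraic point has maximal arithmetic degree. The affirmative answer extends to non-invertible maps of surfaces, and to those of threefolds without invariant rational functions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a dominant rational self-map $f$ of a projective variety $X$ over a number field $K$. The first dynamical degree $\delta_f$ is the growth rate of the degrees of the iterates of $f$, and the arithmetic degree $\alpha_f(x)$ is the growth rate of the height along the orbit of $x$. The second never exceeds the first. This paper is about how often they are equal.

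\begin{defn}[{\cite[Definition 1.4]{SS20}}]
Suppose $\delta_f>1$, and let $K\subset L\subset\overline K$ be a field. The pair $(X,f)$ \emph{has densely many $L$-rational points with maximal arithmetic degree} if some Zariski dense subset of $X(L)$ consists of points $x$ whose orbits are well defined and pairwise disjoint, and which satisfy $\alpha_f(x)=\delta_f$.
\end{defn}

The main theorem of Sano and Shibata treats morphisms.

\begin{thm}[{\cite[Theorems 1.8 and 1.11]{SS20}}]\label{thm_ss}
If $f$ is a surjective morphism and $\delta_f>1$, then $(X,f)$ has densely many $\overline K$-rational points with maximal arithmetic degree. If $X$ is unirational over $K$, the points can be taken in $X(K)$.
\end{thm}

\begin{ques}[{\cite[Questions 1.5 and 1.9]{SS20}}]\label{ques}
Does the first assertion of Theorem \ref{thm_ss} hold for dominant rational maps? If $X$ is potentially dense, can the points be taken over one number field?
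\end{ques}

Some polynomial maps of $\A^2$ were treated in \cite{KS14} and in the appendix of \cite{SS20}. The second question was settled for morphisms of smooth surfaces in \cite{SS21}. Matsuzawa and Wang \cite{MW22} found points with $\alpha_f(x)=\delta_f$ when $\delta_f$ is larger than all the other dynamical degrees. For arbitrary $f$, Matsuzawa and Xie \cite[Theorem 1.2]{MX24} proved that the points with $\alpha_f(x)\geq\delta_f-\varepsilon$ are dense, and asked whether $\varepsilon$ can be removed.

We first extend Theorem \ref{thm_ss} to rational maps in low dimension.

\begin{thm}\label{thmA}
Let $f$ be a dominant rational self-map of a projective variety $X$ over a number field $K$, with $\delta_f>1$. Assume one of the following.
\begin{itemize}
\item[(a)] $\dim X\leq 2$.
\item[(b)] $\dim X=3$ and $f$ is birational.
\item[(c)] $\dim X=3$ and every $f$-invariant rational function is constant.
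\end{itemize}
Then $(X,f)$ has densely many $\overline K$-rational points with maximal arithmetic degree. In cases {\rm(a)} and {\rm(b)}, if $X_{\overline K}$ is unirational, then $\overline K$ can be replaced by a finite extension of $K$.
\end{thm}

Our second result shows that the bound on the dimension is optimal.

\begin{thm}\label{thmB}
For every $N\geq4$ there is a birational self-map $f$ of $\PP^N_\Q$ with $\delta_f>1$ such that $\overline\alpha_f(x)<\delta_f$ for every $x\in\PP^N(\overline\Q)$ whose orbit is well defined.
\end{thm}

\begin{cor}
The first part of Question \ref{ques} has an affirmative answer for all birational maps in dimension $N$ if and only if $N\leq3$. The second part has an affirmative answer for all birational self-maps of $\PP^N$ if and only if $N\leq 3$.
\end{cor}

\begin{rem}
For dominant rational maps, the two theorems decide the first part of Question \ref{ques} in every dimension except three. In dimension three we leave one case open: non-invertible maps with a non-constant invariant rational function.
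\end{rem}

Matsuzawa and Xie observed in \cite[Section 3]{MX24} that a counterexample would follow from a family of maps whose dynamical degree drops at every algebraic parameter. We construct a one-parameter family of this kind with three-dimensional fibers. It encodes a machine which lists integer polynomials in the parameter $t$. The whole machine fits into one formal arc in $(\PP^1)^3$: its state is the center of one coordinate, its two counters are the pole orders of the other two, and the current polynomial is a leading coefficient. If $t$ is algebraic, that coefficient eventually vanishes. We prove that this single cancellation lowers the dynamical degree. The proof needs no information on the later orbit of the arc or on the other contracted divisors.

For birational maps of surfaces, heights rule out such a family, and this gives the fibered case of Theorem \ref{thmA}~(b). The other cases combine the method of \cite{MW22,MX24} with $p$-adic interpolation. For (c) we also use an argument from \cite{HK26}.

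Section \ref{sec_prelim} recalls the results we need, and Section \ref{sec_gen} constructs points of large arithmetic degree in any dimension. Theorem \ref{thmA} is proved in Sections \ref{sec_surf} and \ref{sec_three}, and Theorem \ref{thmB} in Section \ref{sec_four}. The machine is built in the appendix.

\section{Preliminaries}\label{sec_prelim}

\begin{notation}\
\begin{itemize}
\item Varieties are geometrically integral. In the proof of Theorem \ref{thmA} we replace $K$ by finite extensions freely.

\item $I_f$ is the indeterminacy locus of $f$, and $O_f(x)$ is the forward orbit of $x$. The orbit is \emph{well defined} if it avoids $I_f$. It is \emph{generic} in a variety $Z$ containing it if each proper closed subset of $Z$ contains $f^n(x)$ for only finitely many $n$.

\item For $H$ ample and $d=\dim X$, put
$\lambda_i(f)=\lim_n((f^n)^*H^i\cdot H^{d-i})^{1/n}$ and $\delta_f=\lambda_1(f)$. These are birational invariants. The degree $\deg_Hf^n=((f^n)^*H\cdot H^{d-1})$ is submultiplicative up to a constant, so it is at least $c\,\delta_f^n$ for some $c>0$. If $f$ preserves each fiber of a fibration, then $\delta_f$ is the first dynamical degree of $f$ on the generic fiber. See \cite{Dan20}.

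\item $\mu_f$ is the largest ratio $\lambda_i(f)/\lambda_{i-1}(f)$ which is smaller than $\delta_f$, or $0$ if there is none. We have $\mu_{f^r}=\mu_f^r$. A birational surface map with $\delta_f>1$ has $\mu_f=\delta_f^{-1}$.

\item For an ample height $h\geq1$, the numbers $\overline\alpha_f(x)$ and $\underline\alpha_f(x)$ are the upper and lower limits of $h(f^n(x))^{1/n}$. When they agree we write $\alpha_f(x)$. We use the relations $\overline\alpha_f(x)\leq\delta_f$ and $\underline\alpha_{f^r}(x)=\underline\alpha_f(x)^r$; see \cite{Mat20} and \cite[Section 2]{MW22}.

\item On an irreducible projective curve, $h_D/h_H\to\deg D/\deg H$ as an ample height $h_H$ tends to infinity. So the arithmetic degree of an infinite orbit on a curve is the degree of the map.
\end{itemize}
\end{notation}

In the next three theorems, $f$ is a dominant rational self-map of a $d$-dimensional projective variety $X$ over $K$.

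\begin{thm}[{\cite[Remark 3.7]{Xie24}}; cf.~{\cite[Section 3]{MX24}}]\label{thm_big}
Suppose $\delta_f>1$. Let $H$ be ample and $0<\zeta<1$. For all large $m$, the divisor
$$(f^{2m})^*H+(\delta_f\mu_f)^mH-(\zeta\delta_f)^m(f^m)^*H$$
is big on a model resolving $f^m$ and $f^{2m}$.
\end{thm}

\begin{thm}[\cite{Ame11,Poo14}; cf.~{\cite[Proposition 3.24]{Xie22}}]\label{thm_flow}
There are an embedding $\overline K\subset\overline\Q_p$, a finite extension $F_0/\Q_p$ containing $K$, an integer $r\geq1$, and a $d$-dimensional closed unit polydisc $\Omega$ over $F_0$, open in the analytification of a smooth affine open subset of $X$, with the following properties.
\begin{itemize}
\item[(1)] Points of $\Omega$ have well-defined orbits, and $f^r(\Omega)\subset\Omega$.
\item[(2)] There is a tuple of Tate series $G\in\mathcal O_{F_0}\langle\tau,x_1,\dots,x_d\rangle^d$ with $G(n,x)=f^{rn}(x)$ for all $n\geq0$.
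\end{itemize}
\end{thm}

A subvariety $Z$ is \emph{totally invariant} if its strict inverse image under $f$ is $Z$.

\begin{thm}[{\cite[Theorem B]{Can10}}]\label{thm_cantat}
If every $f$-invariant rational function is constant, then $X_{\overline K}$ has only finitely many totally invariant hypersurfaces.
\end{thm}

The following consequence of Theorem \ref{thm_big} is implicit in \cite{MX24}.

\begin{lem}\label{lem_rec}
Suppose $\delta_f>1$.
\begin{itemize}
\item[(1)] Let $\max\{1,\mu_f\}<\rho<\alpha<\delta_f$. There are $m\geq1$, a dense open set $V\subset X$ and a height $h=h_H\geq1$ with the following property. If $O_f(x)\subset V$ and $h(f^{ml}(x))>\rho^{ml}h(x)$ for some $l$, then $\underline\alpha_f(x)\geq\alpha$.
\item[(2)] If $O_f(x)$ is generic in $X$ and $\underline\alpha_f(x)>\max\{1,\mu_f\}$, then $\alpha_f(x)=\delta_f$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Increasing $\alpha$, we may assume $\alpha\rho\geq\delta_f\mu_f$. Take $\zeta<1$ with $\zeta\delta_f>\alpha$, and take $m$ so large that Theorem \ref{thm_big} applies and $\alpha^m+\rho^m\leq(\zeta\delta_f)^m$. Then
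$$h\circ f^{2m}-(\alpha^m+\rho^m)\,h\circ f^m+(\alpha\rho)^mh$$
is bounded below on a dense open set $V$. Since $(\alpha^m-1)(\rho^m-1)>0$, adding a constant to $h$ makes it non-negative there. Thus $u_n=h(f^{m(n+1)}(x))-\rho^mh(f^{mn}(x))$ satisfies $u_{n+1}\geq\alpha^mu_n$. By assumption some $u_n$ is positive, so $\underline\alpha_{f^m}(x)\geq\alpha^m$.

(2) Fix $\rho$ strictly between $\max\{1,\mu_f\}$ and $\underline\alpha_f(x)$. For every $\alpha\in(\rho,\delta_f)$, part (1) applies to a tail of the orbit.
\end{proof}

\section{General case}\label{sec_gen}

Assume $\delta_f>1$, fix the data of Theorem \ref{thm_flow}, and put $g=f^r$. Let $F/F_0$ be a finite extension with $e=[F:\Q_p]\geq2$, and write $\Omega_F\cong\mathcal O_F^d$ for the $F$-points of $\Omega$. By continuity, $G$ is an action of $\Z_p$ on $\Omega_F$.

For an algebraic point $x\in\Omega_F$, let $Z_x$ be the Zariski closure of $O_g(x)$. It contains $G(\Z_p,x)$. A non-zero Tate series in one variable has finitely many zeros. Hence $Z_x$ is irreducible and $O_g(x)$ is generic in it.

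Call a subset of $\Omega_F$ \emph{negligible} if it lies in a closed set of measure zero.

\begin{lem}\label{lem_negl}
Let $V\subset X_{\overline K}$ be dense and open, and let $y\in\Omega_F$. For all $x\in\Omega_F$ outside a negligible set, the $f$-orbit of each point of $G(\Z_p,x)$ lies in $V$, and $O_f(x)\cap O_f(y)=\varnothing$.
\end{lem}

\begin{proof}
Take a proper closed subset $W\subset X$ off which $f^0,\dots,f^{r-1}$ are defined and map into $V$. The compact set $W\cap\Omega_F$ is a finite union of $\Q_p$-analytic manifolds of dimension at most $e(d-1)$. Since $1+e(d-1)<ed$, the compact set $G(\Z_p,W\cap\Omega_F)$ has measure zero. This gives the first assertion.

The set $O_f(y)\cap\Omega_F$ is a union of at most $r$ orbits $O_g(y_i)$. If $O_f(x)$ meets $O_f(y)$, then $x$ lies in one of the negligible sets $G(\Z_p,y_i)$.
\end{proof}

There are only countably many closed subsets of $X_{\overline K}$. So we can choose points one at a time, as in \cite[Lemma 3.1]{SS20}. By Lemma \ref{lem_negl}, $(X,f)$ has densely many $L$-rational points with maximal arithmetic degree as soon as the following holds for some $F$.

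\medskip
\noindent($*$): \emph{For each negligible set $\cN$, some $L$-rational point $x\in\Omega_F\setminus\cN$ has $\alpha_f(x)=\delta_f$.}
\medskip

The next proposition is a local form of \cite[Theorem 1.2]{MX24}, proved by the same choice of points on a general curve. The idea of (3) is from \cite[Proposition 3.7]{HK26}.

\begin{prop}\label{prop_eps}
Let $F$ be sufficiently large. For every $\alpha<\delta_f$ and every negligible set $\cN$, there is an algebraic point $x\in\Omega_F\setminus\cN$ with $\underline\alpha_f(x)\geq\alpha$. We can also require {\rm(1)} together with either {\rm(2)} or {\rm(3)}.
\begin{itemize}
\item[(1)] For a given dominant rational map $\psi$ from $X$ to a curve, the height of $\psi(x)$ exceeds a given bound.
\item[(2)] If $X_{\overline K}$ is unirational, then $x\in X(L)$ for a number field $L$ depending only on $X$ and $F$.
\item[(3)] $Z_x$ is totally invariant under $g$.
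\end{itemize}
\end{prop}

\begin{proof}
We use a finite surjective morphism $\pi:Y\to\PP^d$ and a dominant generically finite map $\phi:Y\dashrightarrow X$. For (2) take $Y=\PP^d$ and $\pi=\mathrm{id}$. Otherwise take $Y=X$ and $\phi=\mathrm{id}$. Let $F$ be so large that these are defined over $F$, and that some point of $Y(F)$ at which both maps are \'etale is sent into $\Omega_F$. Choose a number field $L$, dense in $F$, over which everything is defined. Over some non-empty open set $U\subset\PP^d(F)$, the map $\pi$ has an analytic section $\iota$ such that $\phi\circ\iota$ is an open embedding into $\Omega_F$.

We may assume that $\alpha$ is close to $\delta_f$. Take $\rho,m,V,h$ as in Lemma \ref{lem_rec}~(1). Enlarge $\cN$ so that orbits starting in $\Omega_F\setminus\cN$ stay in $V$, and shrink $U$ so that $\phi(\iota(U))$ misses $\cN$.

Put $A=\pi^*\mathcal O(1)$ and $e_n=((f^n\circ\phi)^*H\cdot A^{d-1})$. On a resolution, $cA-\phi^*H$ is big for some $c>0$. All divisors involved are nef, so $e_n\geq c^{1-d}\deg_Hf^n$. Fix $l$ with $e_{ml}>\rho^{ml}e_0$.

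The lines joining two $L$-points of $U$ are Zariski dense among all lines. Let $\ell$ be a general one. Then $C=\pi^{-1}(\ell)$ is irreducible, $\psi\circ\phi$ is non-constant on $C$, and the pull-backs of $H$ to $C$ by $\phi$ and $f^{ml}\circ\phi$ have degrees $e_0$ and $e_{ml}$. Let $z$ run through the infinite set $\ell(L)\cap U$, and put $x=\phi(\iota(z))$. By Northcott's theorem the height of $z$ tends to infinity. Hence so does the height of $\psi(x)$, and
$$h(f^{ml}(x))/h(x)\longrightarrow e_{ml}/e_0>\rho^{ml}.$$
Lemma \ref{lem_rec}~(1) now gives everything except (3).

For (3), take dense open sets $V_1,V_2$ such that $g:V_1\to V_2$ is finite \'etale. Enlarging $\cN$ at the start, we may assume $G(\Z_p,x)\subset V_1\cap V_2$. The inverse image of $\ell$ in $V_1$ under $\pi\circ g$ is irreducible by Bertini's theorem. Hilbert subsets of $L$ are dense in $F$ (cf.~\cite[Chapter 3]{Ser92}). So we can choose $z$ of large height whose fiber under $\pi\circ g$ is one Galois orbit over $L$. Then $g^{-1}(x)$ is one Galois orbit over $L(x)$. The variety $Z_x$ is defined over $L(x)$ and contains the point $G(-1,x)$ of this orbit. Thus $g^{-1}(x)\subset Z_x$.

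Some $g^n(x)$ is a smooth point of $Z_x$, and $g^n$ is \'etale at $x$. So $Z_x$ is smooth at $x$, and $g^{-1}(Z_x\cap V_2)$ is smooth along $g^{-1}(x)$. Each irreducible component of $g^{-1}(Z_x\cap V_2)$ meets $g^{-1}(x)$, and therefore equals $Z_x\cap V_1$.
\end{proof}

\begin{lem}\label{lem_exact}
There is $\alpha_0\in(1,\delta_f)$ with the following property. If $x\in\Omega_F$ is algebraic, $\underline\alpha_f(x)\geq\alpha_0$, and $Z_x$ is either $X$ or a curve, then $\alpha_f(x)=\delta_f$.
\end{lem}

\begin{proof}
Take $\alpha_0>\max\{1,\mu_f\}$ such that $[\alpha_0^r,\delta_f^r)$ contains no integer. If $Z_x=X$, apply Lemma \ref{lem_rec}~(2) to $g$. If $Z_x$ is a curve, then $\alpha_g(x)$ is an integer in $[\alpha_0^r,\delta_f^r]$.
\end{proof}

\section{Surfaces}\label{sec_surf}

\begin{proof}[Proof of Theorem \ref{thmA} (a)]
Apply Proposition \ref{prop_eps}, with (2) in the unirational case, to $\alpha=\alpha_0$. Since $\alpha_0>1$, the variety $Z_x$ is not a point. So Lemma \ref{lem_exact} gives ($*$).
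\end{proof}

For threefolds we need a statement on families of surface maps. Silverman and Call \cite{SC16} studied the exceptional parameters of such families, and bounded their height in an example. The treatment of base curves in Claim \ref{claim_convex} is in the spirit of Xie's proof of the Kawaguchi--Silverman conjecture for birational surface maps \cite{Xie24}.

\begin{prop}\label{prop_spec}
Let $B$ be a smooth projective curve over $K$, with a height $h_B\geq1$ of degree one. Let $g$ be a birational self-map of a projective surface $S$ over $K(B)$ with $\delta_g>1$. There is $T>0$ such that $\delta_{g_t}=\delta_g$ for all $t\in B(\overline K)$ with $h_B(t)>T$ and $[K(t):K]>T$.
\end{prop}

\begin{proof}
We may pass to finite covers of $B$, change the birational model, and discard finitely many $t$. By \cite[Theorems 0.1 and 1.14]{DF01}, we may assume that $S$ is smooth and $g$ is algebraically stable. This means that for $a\in I_{g^{-1}}$ and $n\geq0$, the point $a_n=g^n(a)$ is never in $I_g$. It implies $(g^n)^*=(g^*)^n$ on divisor classes, and it implies that the points $g^{-n}(b)$ are defined for $b\in I_g$. We may assume that all these points $a,b$ are rational over $K(B)$, that a resolution of $g$ specializes well, and that the indeterminacy points of $g_t^{\pm1}$ are the specializations of those of $g^{\pm1}$.

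If $g_t$ is algebraically stable, then $\delta_{g_t}=\delta_g$, because specialization commutes with $g^*$ and with intersection numbers. Otherwise take a shortest orbit segment $x_0,\dots,x_n$ of $g_t$ from a point $x_0=a(t)$ of $I_{g_t^{-1}}$ to a point $x_n=b(t)$ of $I_{g_t}$. Then $g_t$ is a local isomorphism at $x_0,\dots,x_{n-1}$, and
\begin{equation}\label{eq_segment}
x_i=a_i(t)=(g^{i-n}(b))(t).
\end{equation}
Fix $a$ and $b$. We show that the parameters $t$ arising in this way have bounded degree or bounded height. Each $n$ accounts for only finitely many $t$, since $a_n\neq b$.

Embed $S$ in a projective space, with hyperplane class $H$ and naive height $h$. A rational point of $S$ is then a map from $B$ to that space, and so has a degree.

\medskip
\underline{Case 1}: the degrees of the $a_n$ are bounded.

The equation $a_n(t)=b(t)$ is defined over $K$ and has a bounded number of solutions. So $[K(t):K]$ is bounded.

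\medskip
\underline{Case 2}: the degrees are unbounded, and $a$ lies on a periodic curve.

By algebraic stability, no iterate of $g$ contracts this curve. So $g$ induces an automorphism of the normalization of its cycle. After a base change, some power $g^k$ acts on each component, minus its fixed points, as a translation $\tau$ of $\mathbb G_a$, of $\mathbb G_m$, or of an elliptic curve. Since $\deg a_{n+1}=O(1+\deg a_n)$, the degrees are unbounded on every residue class modulo $k$. Hence the group is not $\mathbb G_a$, and $\tau$ has positive canonical height over $\overline K(B)$.

Apart from finitely many $t$, the equation $a_n(t)=b(t)$ gives $\lfloor n/k\rfloor\,\tau(t)=\sigma(t)$ in one of these groups, with $\sigma$ in a fixed finite set of sections. The canonical height of $\sigma(t)$ is $O(h_B(t))$. That of $\tau(t)$ is asymptotic to a positive multiple of $h_B(t)$; for elliptic curves this is \cite[Theorem B]{Sil83}. So $n$ is bounded once $h_B(t)$ is large, and therefore $h_B(t)$ is bounded.

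\medskip
\underline{Case 3}: the degrees are unbounded, and $a$ lies on no periodic curve.

\begin{claim}\label{claim_convex}
There are $M,c>0$ and a finite union $P$ of cycles of periodic curves such that, for all but finitely many $t$,
$$\max_{|j|\leq M}h(g_t^j(x))\geq2h(x)-c\,h_B(t)$$
whenever $x\in S_t\setminus P_t$ and each $g_t^j$ with $|j|\leq M$ is a local isomorphism at $x$.
\end{claim}

The nef divisor $A_m=(g^m)^*H+(g^{-m})^*H$ on a resolution satisfies $A_m^2\geq2\deg_Hg^{2m}$ and $A_m\cdot H=2\deg_Hg^m$. By Siu's inequality, for every $k$ the divisor $A_m-kH$ is big when $m$ is large. Take $k=4$ and spread out an effective multiple over $B$. Vertical divisors contribute $O(h_B(t))$ to heights, so the required inequality holds off $W_t$ for some curve $W\subset S$. After a base change, the components of $W$ are geometrically irreducible. Let $P$ be the union of the cycles of the periodic ones.

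Let $C$ be any other component. If some $g^j$ with $j\in\Z$ contracts $C$, then $x\notin C_t$ once $M\geq|j|$. Otherwise the curves $g^j(C)$ are pairwise distinct. Their degrees are unbounded, because for every $k$ a big divisor $A_m-kH$ is negative on only finitely many curves. Choose $j$ such that $(g^j)^*H-2H$ has positive degree on the normalization of $C$. It is then ample there, which gives the inequality on $C_t$. This proves the claim.

\medskip
Since $a\notin P$, we may assume $x_0\notin P_t$. Then no $x_i$ lies in $P_t$. Choose $i$ with $h(x_i)$ maximal. If $M\leq i\leq n-M$, the claim gives $h(x_i)\leq c\,h_B(t)$. Otherwise, by \eqref{eq_segment}, $x_i$ is the value at $t$ of one of finitely many sections. In both cases all points of the segment have height at most $c'h_B(t)$, with $c'$ independent of $t$. Fix $j$ with $\deg a_j>c'$. If $n\geq j$, then $h(a_j(t))\leq c'h_B(t)$, and this bounds $h_B(t)$.
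\end{proof}

\section{Threefolds}\label{sec_three}

\begin{proof}[Proof of Theorem \ref{thmA} (b) and (c)]
We keep the notation of Section \ref{sec_gen} and verify ($*$).

\medskip
\underline{Case 1}: every $f$-invariant rational function is constant.

The same holds for $g=f^r$, as one sees by taking symmetric functions. By Theorem \ref{thm_cantat}, we may assume that $\cN$ contains the points of $\Omega_F$ on all totally $g$-invariant surfaces. Take $x$ from Proposition \ref{prop_eps} with $\alpha=\alpha_0$ and with $Z_x$ totally invariant. In general this uses (3). If $f$ is birational, it is automatic by Lemma \ref{lem_negl}, so we may use (2) instead. Now $Z_x$ is neither a point nor a surface, and Lemma \ref{lem_exact} applies.

\medskip
\underline{Case 2}: $f$ is birational and has a non-constant invariant function.

Take a Stein factorization, and replace $r$ by a multiple. We get a rational map $\psi:X\dashrightarrow B$ to a curve, with geometrically integral generic fiber, such that $\psi\circ g=\psi$. On the generic fiber, $g$ has first dynamical degree $\delta_f^r$. Take $T$ from Proposition \ref{prop_spec}.

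Let $K_v$ be the closure of $K$ in $\overline\Q_p$, and enlarge $F$ so that $[F:K_v]>T$. If $x\in\Omega_F$ and $[K(\psi(x)):K]\leq T$, then $\psi(x)\in B(F')$ for one of the finitely many fields $K_v\subset F'\subsetneq F$. Each $B(F')$ is closed of measure zero in $B(F)$, and $\psi$ is generically smooth. So these points $x$ form a negligible set.

Proposition \ref{prop_eps}, with (1) and (2), now gives a point $x\notin\cN$ such that $\underline\alpha_g(x)>1$ and $t=\psi(x)$ has height and degree greater than $T$. By Lemma \ref{lem_negl}, we may assume that the orbit stays where $\psi$ is defined and $g$ is a local isomorphism, and that the fiber $X_t$ is integral. Then $g$ is birational on $Z_x\subset X_t$, so $Z_x$ is neither a point nor a curve. Hence $Z_x=X_t$, and Lemma \ref{lem_rec}~(2) on $X_t$ gives $\alpha_g(x)=\delta_{g_t}=\delta_f^r$.
\end{proof}

\section{Projective spaces of dimension at least four}\label{sec_four}

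We will deduce Theorem \ref{thmB} from the failure of Proposition \ref{prop_spec} for threefolds.

\begin{thm}\label{thm_drop}
There are a birational self-map $g$ of $(\PP^1)^3$ over $\Q(t)$ and a finite set $\Sigma\subset\overline\Q$ such that, for every $t_0\in\overline\Q\setminus\Sigma$, the specialization $g_{t_0}$ is birational and $\delta_{g_{t_0}}<\delta_g$.
\end{thm}

\subsection{Words in shears}
Let $x,y,s$ be the coordinates of $(\PP^1)^3$. A \emph{shear} is a birational map which changes one coordinate $z$ by
$$z\mapsto z+A(w)\qquad\text{or}\qquad z\mapsto m+(z-m)A(w).$$
Here the \emph{argument} $w$ is another coordinate, $A$ is a non-constant rational function, and the \emph{center} $m$ is a rational number. Write $A=A'/A''$ with coprime binary forms, and $z=Z_1/Z_0$. The shear $\sigma$ has a homogeneous lift $\tilde\sigma$ which is linear in $(Z_0,Z_1)$ and sends $Z_0$ to $A''Z_0$. Its determinant $\Delta$ is $(A'')^2$ or $A'A''$, respectively. The shear is an automorphism of $\{\Delta\neq0\}$.

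A \emph{$D$-word} is a composition $g=\sigma_R\circ\dots\circ\sigma_1$ of shears in which $\sigma_j$ changes a coordinate $z_j$ and has argument $z_{j-1}$, where $z_0=z_R=s$, and in which $\deg A_j\geq D$ for all $j$. We extend the indices periodically, and always assume $D\geq6$.

The first lemma counts the points of a general curve which reach one of six planes without having met a determinant.

\begin{lem}\label{lem_fresh}
Let $g$ be a $D$-word over $\C$, and let $Q_*\subset\C$ have six elements. Let $\Gamma\cong\PP^1$ be a very general curve of tridegree $(1,1,1)$. For $k\geq0$, let $\Gamma_k$ be the set of $p\in\Gamma$ such that $\Delta_j$ does not vanish at $\sigma_{j-1}\cdots\sigma_1(p)$ for $1\leq j\leq kR$, and $s(g^k(p))\in Q_*$. Then $|\Gamma_k|\geq c_1\delta_g^k$ for a constant $c_1>0$.
\end{lem}

\begin{proof}
Let $\epsilon_j$ be the degree of the function $z_j\circ\sigma_j\cdots\sigma_1$ on $\Gamma$. Suppose that $\epsilon_{j-1}$ is the largest of the degrees of the three coordinates at stage $j-1$, as it is for $j=1$. Solving the formula of $\sigma_j$ for $A_j$ gives
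\begin{equation}\label{eq_forward}
\epsilon_{j-1}\deg A_j\leq\epsilon_j+\epsilon_{j-1}.
\end{equation}
So $\epsilon_j\geq(D-1)\epsilon_{j-1}$, and $\epsilon_j$ is the largest degree at stage $j$.

By \eqref{eq_forward}, the condition on $\Delta_j$ excludes at most $2(\epsilon_j+\epsilon_{j-1})$ points. The conditions for $j\leq kR$ together exclude at most $(2+\frac4{D-2})\epsilon_{kR}\leq3\epsilon_{kR}$ points. By the Riemann--Hurwitz formula, $s\circ g^k$ takes a value in $Q_*$ at no fewer than $6\epsilon_{kR}-(2\epsilon_{kR}-2)$ distinct points of $\Gamma$. Hence $|\Gamma_k|\geq\epsilon_{kR}$. For $H=\mathcal O(1,1,1)$ we have $H^2\equiv2\Gamma$, so $6\epsilon_{kR}\geq\deg_Hg^k\geq c\,\delta_g^k$.
\end{proof}

Next we pull back a plane. Fix $s_0\in\Q$ which is not the center of any $\sigma_j$. Given $n\geq0$, let $P_{nR}$ be a linear form defining $\{s=s_0\}$. Define trihomogeneous forms $P_{nR-1},\dots,P_0$ by
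\begin{equation}\label{eq_pull}
P_j\circ\tilde\sigma_j=\Phi_jP_{j-1},
\end{equation}
where $\Phi_j$ collects all irreducible factors that divide $\Delta_j$. Let $e_j$ be the degree of $P_j$ in $z_j$.

\begin{lem}\label{lem_back}
For $1\leq j\leq nR$ we have $(D-1)e_j\leq e_{j-1}\leq(1+\deg A_j)e_j$.
\end{lem}

\begin{proof}
By descending induction we may assume that $P_j$ is irreducible, that $e_j$ is the largest of its three degrees, and that $z_j$ is not identically $\infty$ or the center of $\sigma_j$ on $\{P_j=0\}$. Since $e_j>0$, this surface meets $\{\Delta_j\neq0\}$. So $P_{j-1}$ is irreducible and defines its strict transform.

View both surfaces as curves over the function field of the coordinate other than $z_j$ and $z_{j-1}$. On $\{P_j=0\}$, the function $z_{j-1}$ has degree $e_j$ and the function $z_j$ has degree at most $e_j$. On $\{P_{j-1}=0\}$, the function $z_j$ has degree $e_{j-1}$. The formula for $\sigma_j^{-1}$ gives $|e_{j-1}-e_j\deg A_j|\leq e_j$. The other two degrees of $P_{j-1}$ are those of $P_j$. Thus $e_{j-1}$ is the largest, and $P_{j-1}$ involves at least two coordinates, so the induction continues.
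\end{proof}

\subsection{Arcs and configurations}
Let $Q$ be a finite set of \emph{states}. A \emph{configuration} is a tuple $(q,a,b;c)$ with $q\in Q$, \emph{counters} $a,b\in\Z$, and a non-zero \emph{register} $c\in\Q(t)$. We use three kinds of operations. All multipliers $\kappa,\kappa_q$ lie in $\pm t^\Z$.

\begin{itemize}
\item A \emph{translation} sends $(q,a,b;c)$ to $(q,a+i_q,b+j_q;\kappa_qc)$, for given $i_q,j_q\in\Z$ and $\kappa_q$.
\item A \emph{switch} is given by states $q\neq q'$, integers $i,i'\geq0$ and a multiplier $\kappa$. An $a$-switch exchanges $(q,i,b;c)$ with $(q',i',b;\kappa c)$ for all $b,c$. A $b$-switch exchanges $(q,a,i;c)$ with $(q',a,i';\kappa c)$ for all $a,c$. Other configurations are fixed.
\item An \emph{addition} is given by elements $\beta_q\in\Z[t]$. It replaces $c$ by $c+\beta_q$ if $a=0$, and does nothing if $a>0$.
\end{itemize}

The following combinatorial statement is proved in the appendix.

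\begin{prop}\label{prop_machine}
There are a finite set $Q$, a state $q_*$, an integer $b_*\geq0$, a translation, a finite list of switches, and an addition with $\beta_{q_*}=1$, with the following property. Start from $(q_*,0,b_*;1)$, and apply the translation, the switches and the addition cyclically in this order. Then:
\begin{itemize}
\item[(1)] after every operation, $a,b\geq0$ and $c\in\Z[t,t^{-1}]\setminus\{0\}$;
\item[(2)] the state is never $q_*$ when the addition is applied;
\item[(3)] every non-zero algebraic number is a root of some value of $c$.
\end{itemize}
\end{prop}

Replace $Q$ by the disjoint union of six copies of this machine, and embed it in $\Q$. Let $Q_*$ be the set of the six initial states.

An \emph{arc} is a point of $(\PP^1)^3$ over a field of Laurent series in $u$. It \emph{has configuration} $(q,a,b;c)$ if
$$s=q\pm u+O(u^2),\qquad x=c\,u^{-4a-2}(1+O(u)),\qquad \ord_u y=-4b-2.$$
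So $x$ has a pole if $a\geq0$ and a zero if $a<0$, in both cases of order at least two. The same holds for $y$ and $b$. We now realize the operations by shears. The sign of $u$ will play no role, since the exponents are even.

\medskip
\noindent\emph{Translations.} Use $x\mapsto A(s)x$, where $A$ has leading term $\kappa_q(s-q)^{-4i_q}$ at each $q\in Q$. Then use $y\mapsto A(s)y$, where $A$ has leading term $(s-q)^{-4j_q}$.

\medskip
\noindent\emph{Additions.} Use $x\mapsto x+A(s)$, where $A=\beta_q(s-q)^{-2}+O(1)$ at each $q\in Q$. This has the required effect when $a\geq0$ and the new register is non-zero.

\medskip
\noindent\emph{Switches.} Consider an $a$-switch. Put $m=(q+q')/2$, and define the \emph{flip} by $s\mapsto m+(s-m)A(x)$, where $A(\infty)=1$ and $A(0)=-1$. The flip fixes configurations with $a\geq0$. When $a<0$, it exchanges the states $q$ and $q'$ and keeps $a,b,c$. Now compose five operations, in which the translations are trivial outside $q$ and $q'$.
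\begin{itemize}
\item[(i)] Subtract $i+1$ from $a$ in state $q$. In state $q'$, subtract $i'+1$ from $a$ and divide $c$ by $\kappa$.
\item[(ii)] Flip.
\item[(iii)] Add $1$ to $a$ in both states.
\item[(iv)] Flip.
\item[(v)] Add $i$ to $a$ in state $q$. In state $q'$, add $i'$ to $a$ and multiply $c$ by $\kappa$.
\end{itemize}
A configuration in state $q$ changes state twice if $a<i$, once if $a=i$, and never if $a>i$. The same holds for $q'$ and $i'$. So the composition acts as the switch on all configurations with $a\geq0$. For a $b$-switch, use $b$ and $y$ in place of $a$ and $x$.

\medskip
To define $g$, start with the shear of the addition. Follow it by $y\mapsto y+A(s)$, where $A$ has a pole of order $4b_*+2$ at each point of $Q_*$ and is regular at the other states. Then apply the shears of the translation and of the switches. Finally, insert shears which do not affect configurations:
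\begin{itemize}
\item after each shear changing $z\in\{x,y\}$, insert $s\mapsto s+A(z)$ with $A(0)=A(\infty)=0$;
\item before each flip with argument $z$, insert $z\mapsto A(s)z$ with $A=1$ on $Q$.
\end{itemize}
These two rules are applied only to the shears of the original list. In the resulting composition $g=\sigma_R\circ\dots\circ\sigma_1$, the argument of each shear is the coordinate changed by the previous one.

Only the behavior of $A_j$ at its \emph{marked points} has been prescribed. These are the points of $Q$ if the argument is $s$, and $0,\infty$ otherwise. The prescriptions determine the orders of $\Delta_j$ at the marked points, and these orders are zero if the argument is $x$ or $y$. Let $M$ be the largest of them, and put $D=2M+6$. By interpolation, choose all $A_j$ over $\Q(t)$ of degree at least $D$. Then $g$ is a $D$-word.

For $q_*\in Q_*$, consider the arc $\gamma_0=(\xi,\eta,q_*+u)$ with $\xi,\eta$ independent variables, and put $\gamma_j=\sigma_j(\gamma_{j-1})$. Then $\gamma_4$ has configuration $(q_*,0,b_*;1)$. By Proposition \ref{prop_machine} (1) and (2), the later arcs follow the run of the machine.

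\subsection{The drop of the dynamical degree}

\begin{proof}[Proof of Theorem \ref{thm_drop}]
Take the forms $A_j',A_j''$ with coefficients in $\Q[t]$. Choose a finite Galois-stable set $\Sigma\ni0$ such that, at every $t_0\notin\Sigma$, these forms stay coprime and keep their orders at the marked points. Fix an algebraic number $t_0\notin\Sigma$. We write a bar for specialization at $t_0$. Then $\bar g$ is again a $D$-word.

Take $s_0\notin Q$ as in Lemma \ref{lem_back}. For each $n$, form $P_{nR},\dots,P_0$ over $\C(t)$, and write $d_n$ for the resulting degree $e_0$. The specialization of $\tilde\sigma_j$ is dominant. So by Gauss's lemma we can scale all $P_j$ and $\Phi_j$ to have non-zero specializations, and \eqref{eq_pull} holds with bars as well. The forms $\bar P_j$ may be reducible.

\begin{claim}\label{claim_order}
There are $n_0$ and $c_2>0$ such that, for $n\geq n_0$, the form $\bar P_0$ vanishes to order at least $c_2d_n$ along each plane $\{s=q_*\}$ with $q_*\in Q_*$.
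\end{claim}

Represent each coordinate of an arc by a coprime pair of power series. Applying $\tilde\sigma_j$ to $\gamma_{j-1}$ produces a pair for $z_j$ with a common factor $u^{\ell_j}$. Cramer's rule gives
$$0\leq\ell_j\leq\ord_u\Delta_j(\gamma_{j-1})\leq M.$$
Since $\tilde\sigma_j$ sends $Z_0$ to $A_j''Z_0$, we also have
\begin{equation}\label{eq_loss}
\ell_j=\ord_uA_j''(\gamma_{j-1})+\operatorname{pole}z_j(\gamma_{j-1})-\operatorname{pole}z_j(\gamma_j),
\end{equation}
where $\operatorname{pole}=\max\{0,-\ord_u\}$. Put $o_j=\ord_uP_j(\gamma_j)$. This is finite, because $\gamma_j$ lies on no surface defined over $\C(t)$. By \eqref{eq_pull},
\begin{equation}\label{eq_order}
o_{j-1}+\ord_u\Phi_j(\gamma_{j-1})=o_j+\ell_je_j.
\end{equation}
We have $o_{nR}=0$, since $s_0\notin Q$. So Lemma \ref{lem_back} gives
\begin{equation}\label{eq_small}
o_j\leq M\sum_{i>j}e_i\leq\frac{M}{D-2}\,e_j\leq\frac{e_j}2.
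\end{equation}

Let $\bar\gamma_j$ be the successive images of $\gamma_0$ under the shears $\bar\sigma_j$. Define $\bar\ell_j$ and $\bar o_j=\ord_u\bar P_j(\bar\gamma_j)$ in the same way. Then \eqref{eq_loss} and \eqref{eq_order} hold with bars, with the same numbers $e_j$.

By Proposition \ref{prop_machine}~(3), there is a first index $\nu$ at which the register of $\gamma_\nu$ vanishes at $t_0$. Before that index, the arcs $\bar\gamma_j$ have the same states and pole orders as the $\gamma_j$, and their registers are the specialized ones. Since $t_0\neq0$, the shear $\sigma_\nu$ is an addition with $a=0$. The coordinate $x$ has a pole of order $2$ on $\gamma_\nu$, but of order at most $1$ on $\bar\gamma_\nu$. By \eqref{eq_loss},
$$\bar\ell_j=\ell_j\quad(j<\nu),\qquad\bar\ell_\nu\geq\ell_\nu+1.$$

Now let $nR\geq\nu$. Orders of vanishing cannot decrease under specialization. The form $\Phi_j$ divides a power of $\Delta_j$, and $\Delta_j$ keeps its orders at the marked points, so $\Phi_j$ does too. Thus $\ord_u\bar\Phi_j(\bar\gamma_{j-1})=\ord_u\Phi_j(\gamma_{j-1})$ for $j\leq\nu$. Subtract the two versions of \eqref{eq_order}, sum over $j\leq\nu$, and use \eqref{eq_small}:
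$$\bar o_0\geq\bar o_0-o_0=\bar o_\nu-o_\nu+(\bar\ell_\nu-\ell_\nu)e_\nu\geq\frac{e_\nu}2.$$
Here $\bar o_0$ is the order of $\bar P_0$ along $\{s=q_*\}$. By Lemma \ref{lem_back}, $e_\nu\geq d_n\prod_{j\leq\nu}(1+\deg A_j)^{-1}$. Since $\nu$ does not depend on $n$, the claim follows.

\medskip
Apply Lemma \ref{lem_fresh} to $\bar g$, with a curve $\Gamma$ which lies in none of the countably many surfaces $\{\bar P_0=0\}$. The sets $\Gamma_k$ are pairwise disjoint, because $\bar\Delta_1$ vanishes on $Q_*$. Let $p\in\Gamma_k$ with $k\leq n-n_0$. Near $p$, the divisor of $\bar P_0$ is the pull-back of the divisor of $\bar P_{kR}$ by the local isomorphism $\bar g^k$. The form $P_{kR}$ is the form $P_0$ belonging to $n-k$. So by Claim \ref{claim_order}, $\bar P_0|_\Gamma$ vanishes at $p$ to order at least $c_2d_{n-k}$. Its total degree is at most $3d_n$. Therefore
$$3d_n\geq c_1c_2\sum_{k=0}^{n-n_0}\delta_{\bar g}^{\,k}\,d_{n-k}\qquad(n\geq n_0).$$

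The surface $\{P_0=0\}$ is a component of the pull-back of a plane by $g^n$, so $0<d_n\leq\deg_Hg^n$. Hence $\sum_{n\geq n_0}d_n\zeta^n$ is finite and positive for $0<\zeta<1/\delta_g$. Multiply the last inequality by $\zeta^n$, sum over $n\geq n_0$, and divide by this series. We get
$$\sum_{k\geq0}(\delta_{\bar g}\,\zeta)^k\leq\frac3{c_1c_2}\qquad(0<\zeta<1/\delta_g).$$
Letting $\zeta\to1/\delta_g$ shows that $\delta_{\bar g}<\delta_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Multiply $g$ by the identity of $\A^{N-4}$, and regard the result, still called $g$, as a birational self-map of $\PP^{N-1}$ over $\Q(t)$. This does not change $\delta_g$ or $\delta_{g_{t_0}}$. It remains to choose a model on which the parameters in $\Sigma\cup\{\infty\}$ carry no well-defined orbit.

Take general homogeneous coordinates $Z_0,\dots,Z_{N-1}$ over $\Q$, and let $p_i$ be the coordinate point at which $Z_i\neq0$. Since $g\neq\mathrm{id}$, we may assume that $g$ is defined at $p_1$ and $p_2$ and sends them off the line joining them, and hence that no coordinate of $g(p_1)$ or $g(p_2)$ is zero. Take $\varphi\in\Q[t]$ with zero set $\Sigma$ and a large integer $k$. Substitute
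$$Z=[1:\varphi^kw_1:\varphi^{-k}w_2:w_3:\dots:w_{N-1}].$$
Then $g$ becomes a birational self-map $(t,w)\mapsto(t,w')$ of $\A^N$. Let $f$ be its extension to $\PP^N_\Q$. We have $\delta_f=\delta_g>1$.

Let $H_\tau$ be the closure of $\{t=\tau\}$, and let $H_\infty$ be the hyperplane at infinity. Along $H_\tau$ with $\tau\in\Sigma$, the point $Z$ agrees with $p_2$ to order at least $k$. For large $k$, the ratios of the coordinates of $g(Z)$ therefore have the same orders as those of $g(p_2)$, which do not depend on $k$. So $w_1'$ has a pole of strictly higher order than any other coordinate. Thus $f$ contracts $H_\tau$ to the point at infinity of the $w_1$-axis. Along $H_\infty$, the point $Z$ is close to $p_1$, and in the same way $f$ contracts $H_\infty$ to the point at infinity of the $w_2$-axis. The two image points are distinct, so $H_0\cap H_\infty\subset I_f$. Both of them lie in $H_0\cap H_\infty$. Hence no well-defined orbit meets $H_\tau$ for $\tau\in\Sigma\cup\{\infty\}$.

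A well-defined orbit of an algebraic point $x$ therefore stays in $\A^N$, inside one hyperplane $H_{t_0}$ with $t_0\in\overline\Q\setminus\Sigma$. On it, $f$ is conjugate to $g_{t_0}$. So $\overline\alpha_f(x)\leq\delta_{g_{t_0}}<\delta_f$.
\end{proof}

\appendix
\section{A reversible counter machine}

We prove Proposition \ref{prop_machine}. Storing counters as exponents of primes is Minsky's device \cite{Min61}, and reversible two-counter machines were shown to be universal by Morita \cite{Mor96}. We need a particular normal form, so we give a direct construction.

\begin{step}
\emph{Listing polynomials with three counters.}
Put $\Lambda_1(c)=c+1$, $\Lambda_2(c)=tc$ and $\Lambda_3(c)=-tc$. Make $\Z_{\geq0}$ into a tree in which the children of $n$ are $3n+1$, $3n+2$ and $3n+3$. Define $c_0=1$ and $c_{3n+j}=\Lambda_j(c_n)$. The $c_n$ are exactly the non-zero elements of $\Z[t]$ with non-negative constant term. Indeed, this set is stable under the $\Lambda_j$, and each of its elements is reached by induction on the degree.

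Consider the following rules, where $n,m,k\geq0$ and $j\in\{1,2\}$. The last column is the action on the register, when there is one.
$$
\begin{array}{lcll}
(\mathsf I;0,0,0)&\to&(\sD;0,0,0)&\\
(\sD;n,0,k+1)&\to&(\sD';n,0,k)&\\
(\sD';n+1,m,k)&\to&(\sD';n,m+1,k)&\\
(\sD';0,m,k)&\to&(\sD;1,m,k)&\Lambda_1\\
(\sD;n+1,m+1,k)&\to&(\sD;n+4,m,k)&\\
(\sD;n,0,0)&\to&(\sU;n,0,0)&\\
(\sU;n+4,m,k)&\to&(\sU;n+1,m+1,k)\quad&\\
(\sU;j,m,k)&\to&(\sD;j+1,m,k)&\Lambda_{j+1}\Lambda_j^{-1}\\
(\sU;3,m,k)&\to&(\sU';0,m,k)&\Lambda_3^{-1}\\
(\sU';n,m+1,k)&\to&(\sU';n+1,m,k)&\\
(\sU';n,0,k)&\to&(\sU;n,0,k+1)&\\
(\sU;0,0,k)&\to&(\sD;0,0,k+1)&
\end{array}
$$
The sources of the rules are pairwise disjoint, and so are their targets. Every action has the form $c\mapsto\kappa c+\beta$ with $\kappa\in\pm t^\Z$ and $\beta\in\Z[t]$. The rules combine into the moves
\begin{align*}
(\sD;n,0,k+1)&\leadsto(\sD;3n+1,0,k),\\
(\sU;3n+j,0,k)&\leadsto(\sD;3n+j+1,0,k),\\
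(\sU;3n+3,0,k)&\leadsto(\sU;n,0,k+1),
\end{align*}
with actions $\Lambda_1$, $\Lambda_{j+1}\Lambda_j^{-1}$ and $\Lambda_3^{-1}$. By induction on $k$, the machine goes from $(\sD;n,0,k)$ with register $c_n$ to $(\sU;n,0,k)$ with register $c_n$. On the way, the register takes exactly the values $c_{n'}$ for $n'$ at most $k$ generations below $n$. By the last rule, the run from $(\mathsf I;0,0,0)$ with register $1$ is infinite, and its register values are exactly the $c_n$.
\end{step}

\begin{step}
\emph{One integer.}
Store the counters as the exponents of $2$, $3$ and $5$ in a positive integer $J$, starting from $J=7^9$. Put $P=30^4$. Sources and targets become unions of residue classes modulo $P$, and each rule multiplies $J$ by a fraction $\mu/\nu$ with $\nu\leq8$.

Write $J=Pb+r$ with $0\leq r<P$, and let $\varrho$ denote the pair formed by the letter and $r$. If $\varrho$ lies in the source of a rule, let $\nu_\varrho,\kappa_\varrho,\beta_\varrho$ be the data of that rule; otherwise let them be $1,1,0$. If $\varrho$ lies in the target of a rule, let $\mu_\varrho$ be the numerator of that rule; otherwise let it be $1$.

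Suppose that $\varrho$ lies in a source, and write $b=\nu j+i$ with $0\leq i<\nu$. Then $\frac\mu\nu(Pi+r)$ is an integer in $[0,P\mu)$. Write it as $Pi'+r'$ with $0\leq r'<P$. The rule takes the form
$$(\varrho,\ \nu_\varrho j+i)\longmapsto(\varrho',\ \mu_{\varrho'}j+i'),\qquad0\leq i'<\mu_{\varrho'}.$$
The assignment $(\varrho,i)\mapsto(\varrho',i')$ is injective, because $\varrho'$ determines the rule. Along the run $J\geq7^9>8P$, so we always have $j\geq1$.
\end{step}

\begin{step}
\emph{Translations and switches.}
Let $Q$ consist of two states $\varrho^+,\varrho^-$ for each $\varrho$. Let $(\varrho_0,b_*)$ be the initial pair of Step 2, and put $q_*=\varrho_0^+$.

The translation keeps the register. It adds $(1,-\nu_\varrho)$ to $(a,b)$ in state $\varrho^-$, adds $(-1,\mu_\varrho)$ in each state $\varrho^+\neq q_*$, and does nothing in state $q_*$. The switches, in any order, are
$$(\varrho^+,0,b;c)\leftrightarrow(\varrho^-,0,b;\kappa_\varrho c),\qquad
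(\varrho^-,a,i;c)\leftrightarrow(\varrho'^{+},a,i';c).$$
There is one of the first kind for each $\varrho$, and one of the second kind for each assignment $(\varrho,i)\mapsto(\varrho',i')$. The addition has $\beta_{\varrho^-}=\beta_\varrho$ and $\beta_{q_*}=1$, and is zero in the other states.

Suppose that a translation has just produced $(\varrho^+,0,b;c)$ with $b=\nu_\varrho j+i$ and $j\geq1$, as the first one does. An $a$-switch and the addition give $(\varrho^-,0,b;c')$ with $c'=\kappa_\varrho c+\beta_\varrho$. After $j$ translations we reach $(\varrho^-,j,i;c')$, and a $b$-switch gives $(\varrho'^+,j,i';c')$. After $j$ more translations we reach $(\varrho'^+,0,\mu_{\varrho'}j+i';c')$.

No other switch or addition acts in between. An addition or an $a$-switch needs $a=0$. A $b$-switch needs $b<\nu_\varrho$ in state $\varrho^-$, or $b<\mu_\varrho$ in state $\varrho^+$. These conditions occur only at the configurations just listed, and never together, because $j\geq1$. Moreover, each configuration is moved by at most one switch of each kind.

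So the run follows the machine of Step 1, and it never returns to $q_*$, since $\mathsf I$ is not a target. This proves Proposition \ref{prop_machine}. \qed
\end{step}

\end{document}
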